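\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cT}{{\cal T}}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pt}{{\rm pt}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\head}[1]{\medskip\noindent$\bullet$ {\bf #1}\medskip}

\title{Calabi Quasimorphisms and GW Invariants of Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
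\begin{document}
\maketitle

\section{Introduction}

In this paper we prove that the quantum cohomology of every Fano manifold splits off a field. As a consequence, every Fano manifold carries a Calabi quasimorphism and a symplectic quasi-state. We begin with the notation needed for the statements.

Throughout, $X$ is a Fano manifold: a smooth connected complex projective variety of dimension $n\ge1$ with $-K_X$ ample. Write $(a,b)=\int_Xa\cup b$. The small quantum product on $H^*(X,\C)$ is defined from the genus zero GW invariants by the finite sum
$$(a*b,c)=\sum_\beta\la a,b,c\ra_{0,\beta}.$$
Our main result is the following.

\begin{theorem}\label{main}
There is a nonzero class $\varepsilon\in H^{ev}(X,\C)$ with $\varepsilon*\varepsilon=\varepsilon$ and $\varepsilon*H^*(X,\C)=\C\varepsilon$.
\end{theorem}

A Calabi quasimorphism is a homogeneous quasimorphism on the universal cover $\widetilde{Ham}$ of the Hamiltonian group which agrees with the Calabi homomorphism on flows supported in a displaceable open set. A symplectic quasi-state is a normalized monotone functional on continuous functions which is linear on Poisson commuting functions.

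\begin{theorem}\label{calabi}
Let $\omega$ be any symplectic form on $X$ which is deformation equivalent to a K\"ahler form. Then the even quantum cohomology of $(X,\omega)$ over the Novikov field has a field as a direct summand. Hence $(X,\omega)$ admits a Calabi quasimorphism and a symplectic quasi-state.
\end{theorem}

Following Liu and Tian [LiuT], let $\Psi_{\beta,g,m}(C;\cdots)$ denote the GW invariant of genus $g$ attached to $C\in H_*(\overline\cM_{g,m})$. A second corollary is

\begin{theorem}\label{genus}
For every $g\ge0$, some invariant $\Psi_{\beta,g,m}(C;\pt,\pt,\cdots)$ of $X$ is nonzero.
\end{theorem}

Liu and Tian showed that such an invariant forces closed characteristics on separating hypersurfaces of contact type, and Lu [Lu] showed that it bounds the Hofer--Zehnder capacity. Entov and Polterovich [EP1], [EP2] found that a field summand of quantum cohomology gives further dynamical information, in the form of quasimorphisms and quasi-states. Their construction was extended to all closed symplectic manifolds in [U] and [FOOO]. These methods start from a nonvanishing property of GW invariants, which has mostly been verified by computing examples. Here it is derived from the positivity of $-K_X$ alone. We do not address the Weinstein conjecture for general contact manifolds.

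For toric Fano manifolds, Theorem \ref{main} was asked for by Ostrover and Tyomkin [OT] and proved by Galkin [Ga], who suggested that it holds for all Fano manifolds. It would follow from Conjecture $\cO$ of Galkin, Golyshev and Iritani [GGI]. That conjecture holds in many examples, such as flag varieties [CL], but fails in general [GHIKLS]. The genus zero case of Theorem \ref{genus} was proved by Z. Tian for Fano threefolds [T1] and for Fano fourfolds of pseudo-index at least two [T2]. See [St] and [Ta] for related results.

The idea of the proof is to count rational curves of very large degree through one or two general points, with high powers of the cotangent classes at these points. Integrals over the closure of the locus of irreducible curves are nonnegative, and gluing shows that they are supermultiplicative. They are not GW invariants, because the virtual cycle has other components, of unknown sign and comparable size. The main work is to show that the effect of these components is asymptotically a linear change of the insertions (Theorem \ref{compare}). Supermultiplicativity then excludes nilpotents from a dominant factor of the quantum ring.

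Several ingredients are borrowed. The use of freeness at a general point to control GW invariants goes back to Koll\'ar and Ruan (see [St]), and Mandel [Man] used it for the descendants in the quantum period. We use Givental's contraction to quasi-maps [Gi1]. The translation of formal germs in Section 4 is a version, for nodal domains, of the Newton groupoid which Drinfeld [D] attached to the Grinberg--Kazhdan theorem.

Section 2 introduces the generating functions. Section 3 proves transversality for a class of jet conditions. Section 4 describes the normal cone of the moduli space by such conditions, and Section 5 deduces the comparison theorem. The theorems above are proved in Section 6.

\section{Moduli Space of Stable Maps}

Embed $X\subset\PP^r$ by $\cO(1)=-\mu K_X$. The degree $d$ of a curve is its anticanonical degree, and $\ell=\mu d$. Cycles have rational coefficients. We use the algebraic virtual class [BF], which gives the same invariants as the symplectic one [LT].

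A map $f:\PP^1\to X$ is $m$-free if all summands of $f^*T_X$ have degree at least $m$. It is free if it is $0$-free; thus constant maps are free. We use two standard facts.
\begin{itemize}
\item[(F1)] A rational curve through a very general $(m+1)$-tuple of points is $m$-free [K, II.3]. In particular, a nonconstant rational curve through a very general point has degree at least $2$.
\item[(F2)] $X$ is rationally connected [K, V.2], and finitely many jets of a map $\PP^1\to X$ can be prescribed arbitrarily [HT]. By (F1), the map can be taken $m$-free for any given $m$.
\end{itemize}

Let $\nu\in\{1,2\}$ and $\nu+k\ge2$. Let $\cM^\nu_k(d)$ be the stack of genus zero stable maps of degree $d$ with \emph{distinguished} marked points $x_1,\ldots,x_\nu$ and further marked points $p_1,\ldots,p_k$. A variety over this stack is \emph{dominant} if it dominates $X^\nu$ under evaluation at the $x_j$.

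Fix a very general $o=(o_1,\ldots,o_\nu)\in X^\nu$. In the fiber over $o$, the maps with smooth domain form a smooth stack of the expected dimension. We denote its closure by $M^\nu_k(d)$.

\head{Cotangent Classes}

Let $\psi_j$ be the cotangent class at $x_j$. Given a stable map over $o$, choose a function $u$ on the domain with a simple pole at $x_1$ and a zero at another fixed marking. Write the map on the component containing $x_1$ as a vector of polynomials in $u$. For each tree of degree $\ell_\alpha$ in $\PP^r$ attached at $u_\alpha$, multiply this vector by $(u-u_\alpha)^{\ell_\alpha}$. Normalize the result $g(u)$ so that its leading coefficient is a fixed lift of $o_1$.

By [Gi1], the coefficients of $u^{\ell-j}$ in $g$ are regular sections of $\psi_1^{\otimes j}$. The values of $u$ at the other markings are sections of $\psi_1$. By stability these sections have no common zero, and they determine any map with smooth domain. So each $\psi_j$ is semi-ample, and is big on every component of $M^\nu_k(d)$.

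For $\nu=2$ we have on the fiber over $o$ the relations of [LP],
\begin{equation}\label{rel}
\psi_1+\psi_2=\sum\Delta,\qquad \ell\psi_1=\sum\ell_\Delta\,\Delta .
\end{equation}
Here $\Delta$ runs over the boundary divisors separating $x_1$ from $x_2$, and $\ell_\Delta$ is the degree in $\PP^r$ of the side containing $x_2$.

We also use Bezout's inequality [F, 12.3] in the following form.
\begin{itemize}
\item[(B)] Let $V$ be proper and pure-dimensional, and let ${\cal L}$ be semi-ample. Consider the subscheme of an open set of $V$ cut out by sections of line bundles ${\cal L}_j$ with ${\cal L}-{\cal L}_j$ semi-ample. Let $Z_i$ be the closures of its components of codimension $c$, and let $m_i$ be their Samuel multiplicities. Then $\sum m_i\int_{Z_i}\alpha\le\int_V{\cal L}^c\alpha$ for every product $\alpha$ of semi-ample classes.
\end{itemize}

\head{Generating Functions}

Let $Z=(Z_d)$ be a sequence of homology classes on proper spaces over the fibers of $\cM^\nu_k(d)$ at $o$. Put
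$$\la Z\ra=\sum_d\int_{Z_d}\prod_{j=1}^\nu\frac1{1-\psi_j/z}.$$
Classes on $\cM^\nu_k$ are restricted to the fiber before this bracket is applied. All estimates refer to the limit $z\to0^+$.

Let $\phi_a$ and $\phi^a$ be dual bases of $H^*(X)$, and set
$$\Phi(z)=\pt+\sum_{\beta\ne0,\,a}\Big\la\frac{\pt}{z-\psi},\phi_a\Big\ra_{0,\beta}\phi^a .$$
This series converges for $z\neq 0$, as we shall see again in Section 5. For a descendant insertion $t\in H^{ev}(X)[\psi]$ put $\bar t=\sum\la t,1,\phi_a\ra_{0,\beta}\,\phi^a$. The map $t\mapsto\bar t$ is the identity on $H^{ev}(X)$ and does not increase total degree.

\begin{lemma}\label{virtual}
For fixed descendant insertions $t_i$ at $p_i$,
$$\la t_1\cdots t_k\cap[\cM^\nu_k]^\vir\ra=\nu^{k-1}z^{3-\nu-k}\Big[(\Phi^{*\nu},\bar t_1*\cdots*\bar t_k)+O(1+z|\Phi|^\nu)\Big].$$
\end{lemma}

\proof
Let ${\cal S}_\tau(z)$ be the fundamental solution of big quantum cohomology. It satisfies $z\partial_\gamma{\cal S}_\tau=\gamma*_\tau{\cal S}_\tau$, and $\Phi={\cal S}_0(z)\pt$. At a descendant point $t$ one has ([DW], [Gi2])
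\begin{equation}\label{two}
\Big\la\!\Big\la\frac a{z-\psi},\frac b{w-\psi}\Big\ra\!\Big\ra_t=\frac{({\cal S}_\tau(z)a,{\cal S}_\tau(w)b)-(a,b)}{z+w},
\end{equation}
where $\tau=\tau(t)=\bar t+O(t^2)$.

For $\nu=2$, put $a=b=\pt$ and $w=z$, and differentiate $k$ times at $t=0$. For $\nu=1$, put $a=\pt$, take the coefficient in $1/w$ which corresponds to $t_1$, and differentiate $k-1$ times. The lowest power of $z$ occurs when every derivative falls on a factor ${\cal S}_\tau(z)$. This gives the stated term. There are finitely many other terms, since $X$ is Fano.
\QED

\begin{lemma}\label{growth}
There is a constant $C_0$ such that, for $d\ge1$, every monomial in the $\psi_j$ has integral at most $(C_0/d)^d$ over $M^\nu_{2-\nu}(d)$.
\end{lemma}

\proof
For $\PP^r$, with hyperplane class $H$, one has $(\Phi,H^j)=\sum_m(mz)^j(m!\,z^m)^{-r-1}$ for $0\le j\le r$ [Gi1]. By (\ref{two}), the corresponding integrals for $\PP^r$ in degree $\ell$ are at most $C^\ell(\ell!)^{-r-1}$.

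The moduli space for $X$ has codimension $c=(r+1)\ell-d+O(1)$ in that for $\PP^r$. It is cut out by the coefficients of $F(g(u))$, where $F$ runs over the equations of $X$. These are sections of $\psi_1^{\otimes w}$ with $w\le C\ell$. By (B), our integrals are at most $(C\ell)^cC^\ell(\ell!)^{-r-1}\le(C_0/d)^d$.
\QED

The space $M^\nu_{k+1}(d)$ is the universal curve over $M^\nu_k(d)$ for $d>0$. So the string equation holds: adding a marked point multiplies the bracket by $\nu/z$. Put
$$G(z)=\la M^1_2\ra,\qquad \sigma^\nu_k=z^{3-\nu-k}G^\nu .$$
Then $\la M^1_k\ra\le\sigma^1_k$. The series $G$ has nonnegative coefficients, and infinitely many are positive. So $G$ grows faster than any power of $1/z$.

By Lemma \ref{growth}, the terms of $\la M^\nu_k\ra$ with $d>2C_0/z$ have bounded sum, even after multiplication by a fixed polynomial in $d$ and $1/z$. We may therefore always assume
\begin{equation}\label{cut}
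dz\le2C_0 .
\end{equation}

\section{Jet Conditions and Transversality}

Let $J_N$ be the smooth variety of maps ${\rm Spec}\,\C[u]/(u^{N+1})\to X$. Its tangent space at $\gamma$ is the $\C[u]$-module $\gamma^*T_X$.

\begin{definition}
Let $Y$ be a variety and let $v\in\{1,2\}$. A closed subvariety $W\subset Y\times J_N^v$ is an admissible condition of valence $v$ if

(i) it is invariant under rescaling of $u$ in each factor $J_N$;

(ii) its tangent space at a general point is stable under the operators $U_1,\ldots,U_v$, where $U_j$ multiplies the $j$-th jet component by $u$ and kills all other components.
\end{definition}

The same definition applies on \'etale charts if $Y$ is a Deligne--Mumford stack. We identify $W$ with its preimage for larger $N$, and put
$$c(W)=v\dim J_N-\dim W\ \ge\ -\dim Y .$$
By (i) and (ii), the general tangent space contains the vectors $u^j\gamma'$ for $j\ge1$. So $W$ is invariant under all changes of the coordinate $u$. The image of $W$ under a proper map $Y\to Y'$ is admissible. So is each component of its intersection with a general translate of a subvariety of a homogeneous space to which $Y$ maps.

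We impose these conditions on a smooth stack $\cP$ of one of two kinds.
\begin{itemize}
\item A point of a stack of the \emph{first kind} is a free map $\PP^1\to X$ with distinct marked points $x_1,\ldots,x_\nu,q_1,\ldots,q_m$.
\item A point of a stack of the \emph{second kind} ($\nu=2$) is a pair of free maps. The $j$-th map carries $x_j$ and a point $q_0^j$, and further points $q_1,\ldots,q_m$ are distributed between the two.
\end{itemize}
Take admissible conditions $W_\alpha$ of valence one at $q_\alpha$ for $\alpha\ge1$. In the second case take also one of valence two at $(q_0^1,q_0^2)$. Let $\cP(W)\subset\cP\times\prod Y_\alpha$ be the fiber product.

\begin{lemma}\label{proper}
Every dominant component of $\cP(W)$ has the expected dimension $\dim\cP-\sum c(W_\alpha)$.
\end{lemma}

\proof
Only the upper bound needs proof. Pass to parametrized maps, with a distinguished point of each component at $\infty$, and with $q_0^j=0$. If $x_2$ lies on the same component as $x_1$, its position is a free parameter, which we ignore. Let $\bar C$ be the domain, with $q_0^1$ and $q_0^2$ identified in the second case. Then $H^1(\cO_{\bar C})=0$.

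Take a general point $f$ of a dominant component $Z$. Whitney's condition (a) holds generically along the image of $Z$ in $W_\alpha$. So the image of $T_fZ$ lies in a limit $L_\alpha$ of tangent spaces of $W_\alpha$. The space $L_\alpha$ has dimension $\dim W_\alpha$, is stable under the $U_j$, and contains $(0,uf')$.

Put $L_0^+=L_0$. For $\alpha\ge1$ put $L_\alpha^+=\C\oplus L_\alpha$, where the first summand records the motion of $q_\alpha$, and let the local coordinate act by
$$u(a,\lambda)=(0,\ U_1\lambda-a(0,uf')).$$
Map $(a,\lambda)$ to the jet component of $\lambda$ minus $af'$. Each $L^+_\alpha$ is then a skyscraper sheaf on $\bar C$ with an $\cO$-linear map to the jets of $f^*T_X$. Define
$${\cal F}=\ker\Big(f^*T_X\oplus\bigoplus L_\alpha^+\longrightarrow\bigoplus TJ_N^{v_\alpha}\Big),$$
where the arrow is the difference of the two jet maps. This arrow is onto, so $\chi({\cal F})$ is the expected dimension.

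By construction $T_fZ\subset H^0({\cal F})$. Since $Z$ is dominant, these sections generate ${\cal F}$ at $\infty$ on each component. So ${\cal F}$ receives a map from a trivial bundle with finite cokernel. Hence $H^1({\cal F})=0$ and $\dim Z\le\chi({\cal F})$.
\QED

The dominant components, with their intersection multiplicities, form a cycle $\cP\cdot W$. Let $Z(W)$ be the closure of its fiber over $o$. It lies in $M^\nu_m\times\prod Y_\alpha$ in the first case, and in $M^1_{m_1+1}\times M^1_{m_2+1}\times\prod Y_\alpha$ in the second, where $m_1+m_2=m$.

\begin{lemma}\label{bezout}
Fix the $W_\alpha$, with $Y=\prod Y_\alpha$ smooth and projective, and fix $\eta\in H^*(Y)$. Then $\la\eta\cap Z(W)\ra$ is $O(1+\la M^\nu_m\ra)$ in the first case and $O(z\sigma^2_m)$ in the second. In the first case the terms violating (\ref{cut}) have bounded sum.
\end{lemma}

\proof
The cycle $Z(W)$ is effective and the $\psi_j$ are semi-ample. Up to a constant we may therefore replace $\eta$ by a power of an ample class $H_Y$.

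The $W_\alpha$ are defined by fixed polynomials in the coordinates of $Y_\alpha$ and the Taylor coefficients of $g$, homogeneous under rescaling. On $\cP\times Y$ these become sections to which (B) applies, with ${\cal L}=C(d+1)\sum\psi_j+CH_Y$.

Let $c$ be the codimension of $\prod W_\alpha$ in its ambient space. Near the generic point of a component of $\cP(W)$, take $c$ general combinations of the equations. They define a complete intersection which has $\prod W_\alpha$ as a component and still meets $\cP\times Y$ properly. So the intersection multiplicity is at most the Samuel multiplicity in (B).

By (B), each term of $\la\eta\cap Z(W)\ra$ is now bounded by $C((d+1)z)^i$ times a sum of boundedly many terms of the bracket of the ambient moduli space, with $i$ bounded. The lemma follows from (\ref{cut}) and the equality $\sigma^1_{m_1+1}\sigma^1_{m_2+1}=z\sigma^2_m$.
\QED

\section{Normal Cones (local theory)}

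Fix admissible conditions $W_i\subset Y_i\times J_N$ with $Y_i=X$, for $i=1,\ldots,k$. Let $\mathfrak D$ be the stack of prestable pointed curves with, for each $i$, a point of $W_i$ whose jet is based at $p_i$. Let $\cM(W)\subset\cM^\nu_k\times X^k$ be the stack of stable maps over $\mathfrak D$ which have these jets. Its relative deformation and obstruction spaces are $H^0(C,\cT)$ and $H^1(C,\cT)$, where
$$\cT=f^*T_X\Big(-(N+1)\sum p_i\Big).$$

Let ${\cal A}$ be the stack over $\mathfrak D$ of stable maps to $\PP^r$, with no condition on their jets. It is smooth over $\mathfrak D$. The normal cone $\fC$ of $\cM(W)$ in ${\cal A}$ lies in the vector bundle $E=H^0(C,f^*T_{\PP^r}/\cT)$. It is invariant under the kernel of the surjection $E\to H^1(C,\cT)$, and
$$[\cM(W)]^\vir=0_E^![\fC].$$

This class is also the refined pull-back of $\prod W_i$ to $[\cM^\nu_k]^\vir$ [Mano]. The equivariant class of $W_i$ under coordinate changes lies in $H^*(X\times X)[\psi]$. So pairing $[\cM(W)]^\vir$ with classes $\eta_i\in H^*(Y_i)$ gives the GW invariant with descendant insertions $W_{i*}\eta_i$, of degree $\deg\eta_i+2c(W_i)$.

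\head{Clusters and Models}

The \emph{principal components} of a stable map are the components containing a distinguished point. A \emph{cluster} $B$ is a connected component of the union of the other components, or a node joining two principal components. Its valence $v$ is the number of principal components it meets. Its type consists of $v$, its degree $\delta$, and the set $I$ of markings on it.

The clusters of a given type, with their points of $W_i$ for $i\in I$, form a proper stack ${\cal B}$. It carries the vector bundle $E_B=H^0(B,f^*T_{\PP^r}/\cT)$, which surjects onto $H^1(B,\cT)$.

For each type we shall fix a large integer $N'$. A \emph{model} is a stable map consisting of one cluster and $v$ principal components, each of which is $(N'+1)$-free and carries a distinguished point and no other marking. Given a cluster $B$ of any stable map $f$, a model \emph{for} $B$ is a model $f'$ with cluster $B$ whose principal components have the same $N'$-jets at the attaching nodes as those of $f$. It exists by (F2). Its domain $C'$ is obtained from $C$ by contracting the other parts, and $H^1(C',\cT')=H^1(B,\cT)$.

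\begin{lemma}\label{transport}
One can choose $N'$, depending only on $N$ and the type of $B$, with the following property. Let $f_R$ be a deformation of $f$ in $\cM(W)$ over a complete Noetherian local algebra $R$. Let $\fe\subset R$ be the ideal generated by the smoothing parameters of the attaching nodes of $B$. Suppose given a deformation of $f'$ over $R/\fe$ which agrees with $f_R$ on $B$ and has the same $N'$-jets at these nodes.

Then it extends to a deformation $f'_R$ on the contracted domain, compatibly with obstructions: for every Artinian quotient $A$ of $R$ and every small extension of $A$ over $\mathfrak D$, the obstruction for $f'_A$ is the image of the obstruction for $f_A$ under $H^1(C,\cT)\to H^1(B,\cT)$.
\end{lemma}

\proof
\emph{Step I. Translation.} Take a general linear projection $X\to\PP^n$, with affine coordinates $w_1,\ldots,w_n$. Let $H$ be the sum of the ramification divisor and the hyperplane section at infinity. We may assume that $H$ misses the images of all nodes and markings on $B$, including the attaching nodes. Let $h$ be a local equation of $H$. The commuting vector fields $\partial_j=\partial/\partial w_j$ form a frame off $H$, and the fields $h\partial_j$ are regular. By induction, $h^{2|a|}\partial^a\varphi$ is regular for every regular function $\varphi$ and every multi-index $a$.

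Let $\hat C_A$ be the formal completion along $B$ of the domain over an Artinian ring $A$. Let $\theta$ be an $n$-tuple of functions on it such that $\theta/f_A^*h^2$ is regular and topologically nilpotent. Taylor's formula
$$\varphi(f_A+\theta)=\sum_a\frac{\theta^a}{a!}\,(\partial^a\varphi)(f_A)$$
then defines a morphism $f_A+\theta:\hat C_A\to X$. Indeed, the series converges in regular functions, and multiplicativity can be checked after inverting the nonzerodivisor $f_A^*h$.

For each principal component meeting $B$, choose a function $u_j$ on the contracted domain with a simple pole at its distinguished point, vanishing on $B$ modulo $\fe$. Put $\tau=\sum u_j$. The divisor
$$D=2f_A^*H+(N+1)\sum_{i\in I}p_i$$
on $\hat C_A$ is finite and flat over $A$. Let $N'$ be its degree. Let $\chi$ be the characteristic polynomial of $\tau$ acting on $\cO_D$. By the Cayley--Hamilton theorem, $\chi(\tau)$ vanishes on $D$. We may therefore translate by any
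\begin{equation}\label{theta}
\theta=\chi(\tau)\theta_0,\qquad\theta_0\in(\fm_A,u_j)\,A[[u_j]]^{\oplus n},
\end{equation}
and this preserves the prescribed jets at the $p_i$.

Modulo $\fe$ we have $\chi(\tau)=\tau^{N'}$, and $u_1u_2=0$ if $v=2$. So the hypothesis says that, modulo $\fe$, the germ of $f'$ along $B$ is a translate of that of $f$ of the form (\ref{theta}).

\emph{Step II. Obstructions.} The ideal of $B$ in $\hat C$ is supported at the attaching nodes. So $H^1(\hat C,\cT)=H^1(B,\cT)$.

Let $A'\to A$ be a small extension. Cover $\hat C$ by affine open sets, with $D$ contained in the first and disjoint from the others. Lift $f_A$ on each of them, with the prescribed jets. The first lift determines $D$ and $\chi$ over $A'$. Lifting $\theta_0$ arbitrarily, we obtain a global $\theta$ over $A'$. Translating all the local lifts by $\theta$ gives local lifts of $f_A+\theta$.

On the overlaps, the differences of the coordinates $w_j$ are unchanged. So the two obstruction cocycles have the same restriction to $B$.

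\emph{Step III. Extension.} We construct $f'$ and $\theta$ together by induction over small extensions. Suppose $f'_A=f_A+\theta$ on $\hat C_A$, and let $f_{A'}$ be given. By Step II, $f'_A$ has some global lift. On $\hat C$ it differs from a translate of $f_{A'}$ by a section of $\cT'$.

The principal components of the model are $N'$-free. So this section is the sum of a global section and a section which vanishes on $B$ and to order $N'+1$ along the principal branches. Absorb the first summand in the global lift and the second in $\theta_0$.
\QED

We restate this in terms of equations. Let $R_0$ be the complete local ring of a smooth chart of $\mathfrak D$. The deformation ring of $f$ is $S/(s)$, where $S$ is a power series ring over $R_0$ and $s\in S\otimes H^1(C,\cT)$ represents the universal obstruction modulo $\fm\cdot(s)$.

Choose a model for each cluster $B_\alpha$ of $f$. Let $S'/(s')$ be the corresponding presentation for the tuple of models over $R_0$, with $s'$ valued in $\bigoplus H^1(B_\alpha,\cT)$. The chart is smooth over the product of the stacks $\mathfrak D$ of the models and of the $W_i$ for which $p_i$ lies on a principal component. So, up to smooth factors, the cone $\fC'$ of $s'$ is the product of the cones of the models and of these $W_i$.

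The jet map is smooth at $N'$-free curves, so the deformations required in Lemma \ref{transport} exist. We obtain an $R_0$-homomorphism $\rho:S'\to S$. By the compatibility of obstructions and Nakayama's lemma, we may take
\begin{equation}\label{kur}
s=(\rho(s'),s''),
\end{equation}
where $s''$ takes values in the kernel of the surjection $H^1(C,\cT)\to\bigoplus H^1(B_\alpha,\cT)$. In particular this surjection maps the fiber of $\fC$ at $f$ into the fiber of $\fC'$.

\head{The Universal Cones}

Let $\Sigma$ be the locus of models, of all degrees, with cluster of a given type. The map
$$E|_\Sigma\longrightarrow E_B\times_{X^v}J_{N'}^v$$
is smooth and surjective.

\begin{lemma}\label{descent}
There are a cycle $\fc$ and a closed subset $\fb$ in $E_B\times J^v_{N'}$ with the following properties. The components of $\fC$ with generic point over $\Sigma$, with their multiplicities, form the pull-back of $\fc$. The union of the other components meets $E|_\Sigma$ in the preimage of $\fb$.
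\end{lemma}

\proof
Let $f$ and $f'$ be models with the same cluster and jets. Adjoin power series variables to the deformation ring of $f$, so that modulo $\fe$ it carries the universal pair of models with matching jets. Apply Lemma \ref{transport} to this ring.

The space of such pairs is smooth over either factor, so $\rho$ is formally smooth. There is no $s''$ in (\ref{kur}). Hence the two cones have a common smooth pull-back, compatibly with $\fe$ and with the identity of $H^1(B,\cT)$. So the cycle and the closed set in question, including multiplicities, are constant along the fibers of the smooth surjection above. They therefore descend.
\QED

The components of $\fb$ have smaller dimension than a component of $\fc$ must have.

\begin{lemma}\label{adm}
All components of $\fc$ and $\fb$ are admissible, with $Y=E_B$.
\end{lemma}

\proof
Invariance under rescaling is clear. To prove (ii), we construct a global version of $U_j$.

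Choose globally generated bundles $V$ on $\PP^r$ and $V'$ on $\PP^r\times X$, with sections cutting out $X$ and the graph of its inclusion. Let ${\cal V}$ be the smooth stack of the following data: a stable map to $\PP^r$, a point of $Y_i\times J_N$ based at each $p_i$, a section of the pull-back of $V$, and an $N$-jet at each $p_i$ of a section of the pull-back of $V'$. Over ${\cal A}$ this is a vector bundle, with a tautological section vanishing exactly on $\cM(W)$. Let $\Gamma_t$ be the graph of $t^{-1}$ times this section. Then $\fC$ is the limit of $\Gamma_t$ at $t=0$.

Near a model, choose a function $u$ on the universal curve with a simple pole at $x_j$, vanishing on $B$ along $\Sigma$. Let $ev$ be evaluation at $x_j$, with values in the total space of $V$. A tangent vector $\xi\in\ker d\,ev$ consists of an extension of $\cO_C$ by $\cO_C$, together with morphisms from the thickened curve and from its subschemes at the $p_i$ to fixed varieties.

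These morphisms factor through the subring of functions whose value at $x_j$ is undeformed. This subring is an extension of $\cO_C$ by $\cO_C(-x_j)$. Push it out along $u:\cO_C(-x_j)\to\cO_C$. The result is a tangent vector $U\xi$, well defined up to sliding $x_j$ along the curve. This sliding is tangent to all the varieties below, so we ignore it. The construction works in families, and gives a bundle map $U$ with three properties.
\begin{itemize}
\item[(a)] If $\xi$ is tangent to $\Gamma_t$ at a general point, so is $U\xi$. This follows from the functoriality of push-out and the admissibility of the $W_i$.
\item[(b)] If $\xi$ does not smooth a given node, neither does $U\xi$.
\item[(c)] Along $\Sigma$, the map $U$ induces $U_j$ on $E_B\times J_{N'}^v$. Indeed, $u$ vanishes on $B$ and on the other principal component.
\end{itemize}

Call a subvariety $Z\subset{\cal V}$ stable if, at a general point, $ev|_Z$ has rank $r$ and $U$ maps $TZ\cap\ker d\,ev$ into $TZ$. By (a), $\Gamma_t$ is stable.

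Let $Z_0$ be a component of the preimage of $\fc$ or $\fb$. By freeness we can move $f(x_j)$ arbitrarily while fixing the cluster and the jets. By adding sections of $f^*T_{\PP^r}$ vanishing on $B$, we can do the same with the normal vector at $x_j$. So $ev$ maps the fibers of $Z_0\to E_B\times J^v_{N'}$ submersively to the normal bundle of $X$, which has dimension $r$. In particular $ev$ has generic rank $r$ on every subvariety of $\fC$ containing $Z_0$.

Let $Z\supset Z_0$ be a component of $\fC$. Normalize the total space of the family $\Gamma_t$. At a general point over $Z$, the tangent spaces of the $\Gamma_t$ converge to $TZ$. The kernels of $d\,ev$ converge as well, since the rank is constant. So $Z$ is stable.

Next let $Z$ be any stable subvariety, and let $\Delta\not\supset Z$ be the smooth local divisor on which an attaching node persists. Let $Z'\supset Z_0$ be a component of $Z\cap\Delta$. On the normalization of $Z$, at a general point over $Z'$, the logarithmic tangent bundle is a subbundle of $T{\cal V}(-\log\Delta)$. By (b), $U$ preserves logarithmic vector fields. So by continuity it maps the kernel of $d\,ev$ in this subbundle into the subbundle. The image of the subbundle in $T{\cal V}|_{Z'}$ is $TZ'$. Hence $Z'$ is stable.

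Applying this at most twice shows that $Z_0$ is stable. Every general tangent vector of its image lifts to $TZ_0\cap\ker d\,ev$. Now (c) gives (ii).
\QED

Fix a stack $\cP$ of principal components and cluster types ${\cal B}_\alpha$ attached to it. A dominant component of $\fC$ has its generic point over one such stratum, by (F1).

\begin{pro}\label{factor}
The dominant components of $\fC$ with generic point over this stratum are given, with their multiplicities, by
$$\cP\cdot(\fc_\alpha,W_i),$$
where $i$ runs over the markings on the principal components. That is, the two cycles are generically the preimages, in $E$ and in $\bigoplus E_{B_\alpha}$, of the same cycle in $\bigoplus H^1(B_\alpha,\cT)$.
\end{pro}

\proof
Let $D_0$ be the virtual dimension of $\cM(W)$ plus $\sum{\rm rk}\,E_{B_\alpha}$. Virtual dimensions are additive, so $D_0$ is the expected dimension of $\cP(\fc_\alpha,W_i)$.

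Take a dominant component of $\fC$ over the stratum. Project it to $\bigoplus H^1(B_\alpha,\cT)$ and lift the image to $\bigoplus E_{B_\alpha}$. The result has dimension at least $D_0$. By (\ref{kur}) it lies in $\cP(\fc_\alpha\cup\fb_\alpha,W_i)$. By Lemmas \ref{proper} and \ref{adm}, the dominant components of this set have dimension at most $D_0$, and strictly less if some $\fb_\alpha$ is involved. So we obtain a component of $\cP\cdot(\fc_\alpha,W_i)$.

It remains to compare the two cycles at a very general point of an arbitrary component of $\cP\cdot(\fc_\alpha,W_i)$. By the same count, such a point avoids every $\fb_\alpha$. So near the corresponding point, $\fC'$ is supported on the locus where all attaching nodes persist. There it is a smooth pull-back of $\prod\fc_\alpha\times\prod W_i$.

Present the deformation space of $f$ in $S'\hat\otimes_{R_0}S$ by equations $(s',\sigma)$. Here $\sigma=(\sigma_1,\ldots,\sigma_b)$ consists of $s''$ and the equations of the graph of $\rho$. Pull $\fC'$ back to this ambient space. On each of its components, the zero scheme of $\sigma$ is the corresponding fiber product $\cP(\fc_\alpha,W_i)$, up to smooth factors. This has the expected dimension, so $\sigma$ cuts $\fC'$ properly.

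Let ${\cal D}$ be the closure of the graph of $s'/t$, with special fiber $\fC'$. On ${\cal D}\times\C^b$ consider the equations $\sigma=ty$, where $y\in\C^b$. By properness their zero scheme has no component in $t=0$. For $t\ne0$ it is the graph of $(s',\sigma)/t$. Proper intersections with Cartier divisors commute, so intersecting with $t=0$ gives
$$[\fC]=(\sigma\cdot[\fC'])\times\C^b .$$

Finally, the multiplicities of $\sigma\cdot[\fC']$ and of $\cP\cdot(\fc_\alpha,W_i)$ are computed from Samuel multiplicities of the same fiber products. The two ambient spaces are smooth over the same components of $\prod\fc_\alpha\times\prod W_i$. So the multiplicities agree.
\QED

\section{Virtual Moduli Cycles}

We now compute the virtual class from Proposition \ref{factor}.

\head{The Conditions Attached to a Cluster}

Fix a cluster type. The zero section of $\PP(E_B\oplus\cO)$ represents the top Chern class of the universal quotient bundle. Pass to a finite flat projective cover of this stack [KV], and divide by its degree. On the cover, the Chern class is a rational combination of pull-backs of Schubert classes under a morphism to a product of Grassmannians.

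Intersect the closure of $\fc$ with very general translates of these Schubert varieties, and push forward to $X^I\times J^v_{N'}$. By Lemma \ref{adm}, the result is a rational combination $W_{I,\delta}^v$ of admissible conditions. For $v=1$ a dimension count gives
\begin{equation}\label{codim}
c(W^1_{I,\delta})=\sum_{i\in I}c(W_i)+1-|I|-\delta .
\end{equation}
For $v=2$, the number $c$ is again a constant minus $\delta$. Since $c\ge-n|I|$, only finitely many $W^v_{I,\delta}$ are nonzero.

Moreover $W^1_{\emptyset,\delta}=0$ for every $\delta$. Stability excludes $\delta=0$, and (\ref{codim}) excludes $\delta\ge2$. For $\delta=1$ the cycle would be a multiple of the whole of $J_{N'}$. But by (F1) no rational curve of degree one passes through a general point.

For a single condition $W=W_i$ define
$${\bf R}W=W+\sum_{\delta\ge1}W^1_{\{i\},\delta},$$
and extend ${\bf R}$ linearly. The added terms have smaller $c$, and $c\ge-n$. So ${\bf R}$ is invertible.

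\begin{pro}\label{expand}
Suppose the translates used for different clusters are jointly very general with respect to $W_1,\ldots,W_k$. Then, for $\eta\in H^*(X^k)$,
$$\la\eta\cap[\cM(W)]^\vir\ra=\la\eta\cap Z({\bf R}W_1,\ldots,{\bf R}W_k)\ra+O(z\sigma^\nu_k).$$
Moreover $|\Phi|=O(G)$.
\end{pro}

\proof
Only the dominant components of $\fC$ contribute over $o$. Take one, and lift its support to the compactified stratum, which is a fiber product of moduli spaces for the principal components and the clusters. There both $E$ and $\bigoplus E_{B_\alpha}$ surject onto the coherent sheaf with fibers $\bigoplus H^1(B_\alpha,\cT)$.

After blowing up the support, the torsion-free quotient of this sheaf is a vector bundle. By Proposition \ref{factor}, our component and the corresponding component of $\cP\cdot(\fc_\alpha,W_i)$ are the preimages of one cone in this bundle. So their intersections with the zero sections agree.

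Compute the second intersection with the Schubert varieties. By Kleiman's transversality theorem, it is the closure of the intersection over the open stratum $\cP$. The classes $\psi_j$ and $\eta$ come from the principal components and from $X^k$, so we may push forward to these factors. Refined pull-back to $\cP$ commutes with intersection and with proper push-forward, and all pull-backs here are proper by Lemma \ref{proper}. Thus each cluster is replaced by the condition $W^v_{I,\delta}$ at its attaching nodes.

Clusters of valence one without markings contribute zero. So $\la\eta\cap[\cM(W)]^\vir\ra$ is exactly a finite sum of brackets of cycles $Z$. The terms of the first kind with $m=k$ add up to the stated main term. The others are of the first kind with $m<k$, or of the second kind with $m\le k$.

We estimate these by Lemma \ref{bezout}. For $\nu=1$ this proves the formula. Taking $k=1$ and $W_1$ the diagonal of $X\times J_0$, we get $z(\Phi-\pt,\eta)=O(zG)$. So $|\Phi|=O(G)$.

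For $\nu=2$ and $k=0$ only terms of the second kind remain. Together with Lemma \ref{virtual}, this gives $\la M^2_0\ra=O(\sigma^2_0)$. By the string equation, $\la M^2_m\ra=O(\sigma^2_m)$ for all $m$. This bounds the remaining terms.
\QED

Let $A=\bigoplus_pH^{p,p}(X,{\mathbb R})$. Since GW classes are algebraic, $A$ is a subalgebra for $*$ which contains $\Phi(z)$ for real $z$. The Poincar\'e pairing is nondegenerate on $A$. Choose a sequence $z\to0^+$ along which the limit
$$e=\lim\Phi(z)/G(z)\in A$$
exists. All limits below are taken along this sequence.

\begin{theorem}\label{compare}
There is a linear automorphism $\Theta$ of $A$, with $\Theta1=1$, such that for all $\nu$, $k$ and $\gamma_i\in A$,
$$\lim\frac{\la\gamma_1(p_1)\cdots\gamma_k(p_k)\cap M^\nu_k\ra}{\sigma^\nu_k}=\nu^{k-1}\,(e^{*\nu},\ \Theta\gamma_1*\cdots*\Theta\gamma_k).$$
\end{theorem}

\proof
Let $W^0\subset X\times J_0=X\times X$ be the diagonal. Then $Z(W^0,\ldots,W^0)$ is the graph of evaluation on $M^\nu_k$. Put
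$$T={\bf R}^{-1}W^0,\qquad\Theta\gamma=\overline{T_*\gamma}.$$
The cycle $T-W^0$ consists of conditions with $c<0$. So $\Theta-1$ strictly lowers degree, and $\Theta$ is an automorphism fixing $1$.

We arrange the genericity as follows. Let $k_0$ be a countable algebraically closed field of definition of $X$. Only finitely many translates enter into $T$. Choose each of them generic over a field of definition of the condition to which it is applied. For the marked points $p_1,\ldots,p_k$, use conjugates of this whole collection of choices which are algebraically independent over $k_0$. This gives operators ${\bf R}_i$ and cycles $T_i$ with ${\bf R}_iT_i=W^0$. Each $T_i$ is algebraically equivalent to $T$, so it defines the same map $\Theta$.

Now apply Proposition \ref{expand} multilinearly to $T_1,\ldots,T_k$, and evaluate the virtual side by Lemma \ref{virtual}.
\QED

\section{GW Invariants and Field Summands}

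Call $\gamma\in A$ positive if it is represented by a sum of closed strongly positive $(p,p)$-forms. The positive classes contain an open set, namely a neighborhood of $\sum_pc_1^p$. Products of pull-backs of positive classes and of semi-ample classes have nonnegative integrals on effective cycles.

\begin{pro}\label{super}
There is a constant $c>0$ such that, for $a=\Theta\gamma$ with $\gamma$ positive and for all $\theta>0$,
$$(e*e,\exp(2\theta a))\ \ge\ c\,(e,\exp(\theta a))^2 ,$$
where the exponentials are taken in the quantum ring. Moreover $(e,1)=1$.
\end{pro}

\proof
The last assertion is Theorem \ref{compare} for $\nu=1$, $k=2$ and $\gamma_i=1$. Write $\gamma^{[j]}=\gamma(p_1)\cdots\gamma(p_j)$, and put
$$F_j=\la\gamma^{[j]}\cap M^1_{j+1}\ra,\qquad P_j=\la\gamma^{[j]}\cap M^2_j\ra,\qquad Q_j=\sum_d\int_{M^2_j(d)}\frac{\gamma^{[j]}}{1-\psi_1/z}.$$

\emph{Step I.} Split $p_1,\ldots,p_k$ into sets of sizes $j$ and $k-j$. Take a general member of a component of $M^1_{k-j+1}$, formed at $o_2$, with last marking $q$. The pair $(o_1,f(q))$ is again very general. Attach at $q$ a general member of $M^2_j$, formed for this pair.

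A union of two free curves is unobstructed. So these unions fill out components of the divisor $\sum\Delta$ of (\ref{rel}) on $M^2_k$. Keep only the terms in which the classes on the $o_2$ side have top degree on $M^1_{k-j+1}$. All discarded terms are nonnegative. Therefore
\begin{equation}\label{one}
2zP_k\ \ge\ \la(\psi_1+\psi_2)\gamma^{[k]}\cap M^2_k\ra\ \ge\ \sum_j\binom kjQ_jF_{k-j}.
\end{equation}

\emph{Step II.} By (F2), we can fix $d_0$ such that $M^2_0(d_0)$ is nonempty. Let $b$ be its dimension. Since $\psi_2$ is big, $c_0=\int_{M^2_0(d_0)}\psi_2^b$ is positive.

Let $d\ge1$ and $\ell=\mu(d+d_0)$. On $M^2_j(d+d_0)$, let $\bar\psi_2$ be the pull-back of $\psi_2$ from $M^2_0(d+d_0)$. Let $\Delta_0$ be the divisor obtained from $M^1_{j+1}(d)$ by attaching, at the last marking, a curve of degree $d_0$ through $o_2$.

By (\ref{rel}), $\ell\psi_1-\Delta_0$ is effective. On $M^2_0$ all the coefficients $\ell_\Delta$ are at least one. Also $\psi_1$ exceeds its pull-back from $M^2_0$ by an effective divisor. Hence $\ell\psi_1-\bar\psi_2$ is effective as well. It follows that
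$$\ell^{b+1}\int_{M^2_j(d+d_0)}\gamma^{[j]}\psi_1^{i+b+1}\ \ge\ \int_{\Delta_0}\gamma^{[j]}\psi_1^i\bar\psi_2^b\ =\ c_0\int_{M^1_{j+1}(d)}\gamma^{[j]}\psi_1^i .$$
Sum over $i$ and over $1\le d\le2C_0/z$. By Lemma \ref{bezout}, the omitted terms of $F_j$ are $o(\sigma^1_{j+1})$. Thus
\begin{equation}\label{second}
Q_j\ \ge\ cF_j-o(\sigma^1_{j+1}),\qquad c=c_0(3\mu C_0)^{-b-1}.
\end{equation}
The constant $c$ does not depend on $j$.

\emph{Step III.} Combine (\ref{one}) and (\ref{second}), divide by $z^{2-k}G^2$, and apply Theorem \ref{compare}. We get
$$2^k(e*e,a^{*k})\ \ge\ c\sum_j\binom kj(e,a^{*j})(e,a^{*(k-j)}).$$
Multiply by $\theta^k/k!$ and sum over $k$.
\QED

\noindent{\bf Proof of Theorem \ref{main}:}
Write $A\otimes\C=\bigoplus A_i$ as a sum of local algebras, with maximal ideals $\fm_i$ and characters $\chi_i$. Let $e_i$ be the components of $e$. Consider only those $i$ with $e_i\ne0$; there is at least one. Let $D_i$ be the largest integer with $\fm_i^{D_i}e_i\ne0$.

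Choose $a$ generic among the classes allowed in Proposition \ref{super}. The numbers $\chi_i(a)$ are then distinct, and
$$(e,\exp\theta a)=\sum_i\exp(\theta\chi_i(a))\,f_i(\theta),\qquad (e*e,\exp2\theta a)=\sum_i\exp(2\theta\chi_i(a))\,g_i(\theta),$$
where $f_i$ and $g_i$ are polynomials of degree at most $D_i$.

In fact $\deg f_i=D_i$. The nonzero ideal $\fm_i^{D_i}e_i$ pairs nontrivially with $1$, since the pairing is nondegenerate. For $D_i>0$, the $D_i$-th powers of elements of $\fm_i$ span $\fm_i^{D_i}$. So the leading coefficient of $f_i$ is nonzero for generic $a$.

Let $\lambda=\max{\rm Re}\,\chi_i(a)$, and let $D$ be the largest $D_i$ among the indices attaining this maximum. A nonzero trigonometric sum does not tend to zero. So along some sequence $\theta\to\infty$, the right side in Proposition \ref{super} is at least a positive multiple of $\theta^{2D}\exp(2\lambda\theta)$. The left side is $O(\theta^D\exp(2\lambda\theta))$.

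Hence $D=0$, and $g_i=(e_i,e_i)\ne0$ for some index attaining the maximum. For this index we have $\fm_ie_i=0$ and $e_i*e_i\ne0$. So $e_i\notin\fm_i$. Thus $e_i$ is invertible in $A_i$, and $\fm_i=0$. Therefore $A_i=\C\varepsilon$ for an idempotent $\varepsilon$, and $\varepsilon*e\ne0$.

It remains to pass from $A$ to the whole cohomology. The quantum product respects the grading of $\bigoplus H^{p,q}$ by $p-q$. The part of degree zero of $\varepsilon*H^*(X,\C)$ is $\C\varepsilon$. Suppose it had a nonzero homogeneous element $\gamma$ of another degree. By Poincar\'e duality, $\gamma*\gamma'=\varepsilon$ for some $\gamma'$. But $\gamma$ is nilpotent, because the grading is bounded. This is a contradiction.
\QED

\noindent{\bf Proof of Theorem \ref{calabi}:}
We use Abrams' quantum Euler class [A]. In a commutative Frobenius algebra over a field of characteristic zero, the element ${\cal E}=\sum\phi_a\phi^a$ satisfies $({\cal E},b)={\rm Tr}(b)$. So it annihilates the nilradical. Its square is zero on each nonreduced local factor, and it is invertible on each factor which is a field. Thus there is a field summand if and only if ${\cal E}^2\ne0$.

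Apply this to $H^{ev}(X)$ over the Novikov field, where the class $\beta$ has weight $T^{\omega(\beta)}$. By deformation invariance, the GW invariants of $\omega$ are those of $X$. So ${\cal E}^2$ is a finite sum of powers of $T$. Its value at $T=1$ is nonzero by Theorem \ref{main}. This proves the first assertion.

If the even quantum cohomology of a closed symplectic manifold has a field summand, then the homogenized spectral invariant of its unit gives a Calabi quasimorphism and a symplectic quasi-state ([EP1], [EP2], [U], [FOOO]). This proves the second.
\QED

\noindent{\bf Proof of Theorem \ref{genus}:}
Let $\Gamma_d$ be the contribution of curves of degree $d$ to the operator $c_1*$. Let $V$ be the smallest subspace of $H^{ev}(X)$ which contains $\pt$ and is stable under all $\Gamma_d$. The quantum differential equation reads $(dz-\Gamma_0)\Phi_d=\sum_{\delta>0}\Gamma_\delta\Phi_{d-\delta}$, where $\Phi_d$ is the term of degree $d$. So $\Phi(z)\in V$, and hence $e\in V$.

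Call a pair $(a,b)$ null if all invariants $\Psi_{\beta,g,m}(C;a,b,\cdots)$ vanish after summation over the classes $\beta$ of any fixed degree. Suppose $(a,b)$ is null. Take a boundary cycle $C$ on which $a$ lies on a rational tail together with $j+1$ insertions of $c_1$. The splitting and divisor axioms give
$$\sum_\delta\delta^j\,\Psi_{d-\delta,g,m}(C';\Gamma_\delta a,b,\cdots)=0\qquad\mbox{for all }j\ge0.$$
So each pair $(\Gamma_\delta a,b)$ is null.

If $(\pt,\pt)$ were null, then $(e,e)$ would be null too. But the handle element acts on $\C\varepsilon$ by $(\varepsilon,\varepsilon)^{-1}$. The gluing axioms therefore give
$$\sum_\beta\Psi_{\beta,g,3}([\pt];e,e,\varepsilon)=(\varepsilon,\varepsilon)^{-g}\,(e*e,\varepsilon)\ne0 .$$
\QED

\begin{thebibliography}{GHIKLS}

\bibitem[A]{a} L. Abrams, The quantum Euler class and the quantum cohomology of the Grassmannians, {\it Israel J. Math.} {\bf 117} (2000).

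\bibitem[BF]{bf} K. Behrend and B. Fantechi, The intrinsic normal cone, {\it Invent. Math.} {\bf 128} (1997).

\bibitem[CL]{cl} D. Cheong and C. Li, On the conjecture $\cO$ of GGI for $G/P$, {\it Adv. Math.} {\bf 306} (2017).

\bibitem[D]{d} V. Drinfeld, The Grinberg--Kazhdan formal arc theorem and the Newton groupoids, {\it Preprint} (2018).

\bibitem[DW]{dw} R. Dijkgraaf and E. Witten, Mean field theory, topological field theory, and multi-matrix models, {\it Nuclear Phys. B} {\bf 342} (1990).

\bibitem[EP1]{ep1} M. Entov and L. Polterovich, Calabi quasimorphism and quantum homology, {\it Int. Math. Res. Not.} (2003).

\bibitem[EP2]{ep2} M. Entov and L. Polterovich, Symplectic quasi-states and semi-simplicity of quantum homology, {\it Contemp. Math.} {\bf 460} (2008).

\bibitem[F]{f} W. Fulton, {\it Intersection Theory}, second edition, Springer (1998).

\bibitem[FOOO]{fooo} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory, {\it Mem. Amer. Math. Soc.} {\bf 260} (2019).

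\bibitem[Ga]{ga} S. Galkin, The conifold point, arXiv:1404.7388.

\bibitem[GGI]{ggi} S. Galkin, V. Golyshev and H. Iritani, Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures, {\it Duke Math. J.} {\bf 165} (2016).

\bibitem[GHIKLS]{gh} S. Galkin, J. Hu, H. Iritani, H. Ke, C. Li and Z. Su, Revisiting Gamma conjecture I: counterexamples and modifications, {\it Preprint} (2024).

\bibitem[Gi1]{gi1} A. Givental, Equivariant Gromov--Witten invariants, {\it Int. Math. Res. Not.} (1996).

\bibitem[Gi2]{gi2} A. Givental, Symplectic geometry of Frobenius structures, in {\it Frobenius Manifolds}, Vieweg (2004).

\bibitem[HT]{ht} B. Hassett and Y. Tschinkel, Weak approximation over function fields, {\it Invent. Math.} {\bf 163} (2006).

\bibitem[K]{k} J. Koll\'ar, {\it Rational Curves on Algebraic Varieties}, Springer (1996).

\bibitem[KV]{kv} A. Kresch and A. Vistoli, On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map, {\it Bull. London Math. Soc.} {\bf 36} (2004).

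\bibitem[LP]{lp} Y.-P. Lee and R. Pandharipande, A reconstruction theorem in quantum cohomology and quantum $K$-theory, {\it Amer. J. Math.} {\bf 126} (2004).

\bibitem[LT]{lt} J. Li and G. Tian, Comparison of algebraic and symplectic Gromov--Witten invariants, {\it Asian J. Math.} {\bf 3} (1999).

\bibitem[LiuT]{liut} G. Liu and G. Tian, Weinstein conjecture and GW invariants, arXiv:dg-ga/9712020.

\bibitem[Lu]{lu} G. Lu, Gromov--Witten invariants and pseudo symplectic capacities, arXiv:math/0103195.

\bibitem[Man]{man} T. Mandel, Fano mirror periods from the Frobenius structure conjecture, {\it Preprint} (2019).

\bibitem[Mano]{mano} C. Manolache, Virtual pull-backs, {\it J. Algebraic Geom.} {\bf 21} (2012).

\bibitem[OT]{ot} Y. Ostrover and I. Tyomkin, On the quantum homology algebra of toric Fano manifolds, {\it Selecta Math.} {\bf 15} (2009).

\bibitem[St]{st} J. Starr, Symplectic invariance of rational surfaces on K\"ahler manifolds, arXiv:1803.06412.

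\bibitem[Ta]{ta} N. Tausik, Gromov--Witten nonvanishing and symplectic deformations of toric varieties, arXiv:2611.13422.

\bibitem[T1]{t1} Z. Tian, Symplectic geometry of rationally connected threefolds, arXiv:1006.2486.

\bibitem[T2]{t2} Z. Tian, Symplectic geometry and rationally connected 4-folds, arXiv:1208.4343.

\bibitem[U]{u} M. Usher, Deformed Hamiltonian Floer theories, capacity estimates, and Calabi quasimorphisms, {\it Geom. Topol.} {\bf 15} (2011).

\end{thebibliography}
\end{document}
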